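\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{|\mathbb{S}^{n}|}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ze}{\zeta}
\newcommand{\del}{\partial}
\newcommand{\bn}{\bar\nabla}
\newcommand{\W}{\tilde W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}

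\begin{document}

\title[Outward minimising domains]{Alexandroff-Fenchel inequalities for outward minimising domains via slender hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Alexandroff-Fenchel inequalities; $k$-convex domains; Outward minimising sets; Inverse curvature flow; Hessian eigenvalue}

\begin{abstract}
We prove the sharp Alexandroff-Fenchel inequality between the integrals of the $k$-th and the $(k-1)$-st mean curvature for all outward minimising $k$-convex domains of $\R^{n+1}$. This extends the theorem of Guan and Li beyond starshaped domains, and Huisken's theorem on the total mean curvature to every order $k$. Without any minimising property, and for arbitrary topology, we obtain the same inequality for $k$-convex domains whose circumradius is at most $(n-k+1)/(n-k)$ times their volume radius. An application is the Faber-Krahn inequality for the Hessian operators on starshaped domains, with no assumption on the level sets of the eigenfunction. The proof replaces the domain by a long and thin starshaped domain of $\R^{n+2}$, to which the smooth inverse curvature flow applies.
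\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{The role of starshapedness}

Throughout the paper
\[n\geq 2,\qquad 1\leq k\leq n-1,\qquad m=n-k.\]
A \emph{domain} is a non-empty bounded open set with smooth boundary, which need not be connected. For a domain $\Om\subset\R^{n+1}$ with boundary $M$, let $H_j$ be the normalised $j$-th mean curvature of $M$. We scale the quermassintegrals so that they equal one on the unit ball $B$:
\[\W_0(\Om)=\frac{|\Om|}{|B|},\qquad \W_{j+1}(\Om)=\frac{1}{\Sn}\int_M H_j .\]
Convex domains satisfy the Alexandroff-Fenchel inequality
\begin{equation}\label{AF}
\W_{k+1}(\Om)\geq \W_k(\Om)^{\frac{m}{m+1}},
\end{equation}
see \cite{Schneider}. It is expected that \eqref{AF} holds as soon as $\Om$ is \emph{$k$-convex}, i.e. $H_1,\dots,H_k\geq 0$. Trudinger \cite{Tru94} proposed a proof by means of envelopes, which turned out to be incomplete, see \cite{GL}. Guan/Li \cite{GL} proved \eqref{AF} for starshaped $k$-convex domains with the inverse curvature flows of Gerhardt \cite{Ger} and Urbas \cite{Urb}. Scheuer \cite{Sch} made their argument quantitative and recorded the removal of starshapedness as an open problem. Starshapedness is what keeps the flow smooth; for other initial data the flow may become singular.

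For $k=1$ there is a way through the singularities, namely the weak inverse mean curvature flow of Huisken/Ilmanen \cite{HI}. With its help Huisken proved \eqref{AF} for outward minimising domains, see \cite{GL,FS}. Agostiniani/Fogagnolo/Mazzieri \cite{AFM} gave a proof by nonlinear potential theory and bounded the total absolute mean curvature of any domain from below in terms of the area of its outward minimising hull. In $\R^3$ the problem has just been solved completely by Li/Li \cite{LL2}; two further proofs are in \cite{A1,A2}.

For $k\geq 2$ we know of no counterpart of the weak flow, and the sharp results in the literature concern special shapes. Besides starshaped domains, these are spiral-starshaped domains \cite{Li}, a class of axisymmetric hypersurfaces \cite{SW} and, for $k=n-1$, hypersurfaces diffeomorphic to a sphere \cite{LL1}. Chang/Wang \cite{CW} obtained \eqref{AF} up to a constant factor for $(k+1)$-convex domains.

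The key observation of this paper is that no weak flow is needed. A very steep graph over $\R^{n+1}$ is starshaped when seen from far away on the vertical axis, whatever its horizontal slices look like. It can be closed up and evolved smoothly for all time, and its slices then behave like a weak flow in $\R^{n+1}$. This yields Huisken's theorem for every $k$. We do not settle \eqref{AF} for all $k$-convex domains; for $n\geq3$ that question remains open.

\subsection{The inequality for the hull}

Let $u=\ip{x}{\nu}$ be the support function of $M$ and $r_\Om=\W_0(\Om)^{1/(n+1)}$ the volume radius of $\Om$. We put $H_k^+=H_k$ at points where $H_1,\dots,H_k>0$, and $H_k^+=0$ elsewhere. Finally we define
\[\W_k^*(\Om)=\inf\{\W_k(\Om')\colon \Om'\supset\Om\ \text{is a $k$-convex domain}\}.\]
All our results are derived from the following theorem, in which nothing is assumed about the curvature.

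\begin{thm}\label{thm:key}
For every domain $\Om\subset\R^{n+1}$ there is a measurable function $\theta\colon M\to[0,1]$ such that
\[\left(\frac{1}{\Sn}\int_M\theta H_k^+\right)^{\frac{m+1}{m}}\geq\frac{1}{\Sn}\int_M\theta uH_k^+\geq\max\big(\W_k^*(\Om),\,r_\Om^{m+1}\big).\]
\end{thm}

One should think of $\theta H_k^+$ as the $k$-th curvature measure of a hull of $\Om$, whose boundary satisfies $H_k=0$ away from $M$. By the Hsiung formula, the middle term is then the quermassintegral $\W_k$ of this hull. We never construct the hull itself, so its regularity plays no role.

\begin{rem}
The use of almost cylindrical hypersurfaces in one more dimension is inspired by the elliptic regularisation in \cite{HI}. The difference is that ours are closed and starshaped, so that the only existence results we need are the classical ones in \cite{CNS4,Ger,Urb}. Envelopes were brought into this problem by Trudinger \cite{Tru94}. Our way of approximating an envelope by an equation with a steep right hand side is akin to that of Berman \cite{Ber} in complex geometry.
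\end{rem}

\subsection{Outward minimising domains}

We call a $k$-convex domain $\Om$ \emph{outward $k$-minimising} if $\W_k^*(\Om)=\W_k(\Om)$, i.e. if no $k$-convex domain containing $\Om$ has smaller $\W_k$.

\begin{thm}\label{thm:OM}
Every domain $\Om\subset\R^{n+1}$ satisfies
\[\frac{1}{\Sn}\int_MH_k^+\geq\W_k^*(\Om)^{\frac{m}{m+1}}.\]
In particular, \eqref{AF} holds for every outward $k$-minimising domain.
\end{thm}

Balls give equality. A domain which is outward minimising for the area in the usual sense is outward $1$-minimising, so the case $k=1$ is a new proof of Huisken's theorem. The next proposition provides examples for all $k$. Those of the second kind may be disconnected, and hence far from starshaped.

\begin{prop}\label{prop:examples}
A domain $\Om\subset\R^{n+1}$ is outward $k$-minimising in each of the following cases.
\begin{enumerate}[(i)]
\item $\Om=\{v<0\}$, where $v\in C^\infty(\R^{n+1})$ is proper and the level sets $\{v=t\}$, $t\geq0$, are regular and strictly $k$-convex. This includes all starshaped, strictly $k$-convex domains.
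\item $\Om=\{v<t\}\Subset\Om_0$, where $\Om_0$ is as in \textup{(i)}, $t$ is a regular value of $v\in C^\infty(\bar\Om_0)$, and the Hessian of $v$ lies in the closed G\r{a}rding cone $\bar\Ga_{k+1}$.
\end{enumerate}
\end{prop}

\subsection{Arbitrary $k$-convex domains}

If $\Om$ is not outward $k$-minimising, passing to the hull decreases $\W_k$. But it also decreases $\W_{k+1}$, and the Hsiung formula compares the two losses. For surfaces in $\R^3$, such a comparison by means of the circumradius is a step in \cite{LL2}; also see \cite{A1,A2}, which use the outward minimising hull. Theorem~\ref{thm:key} makes it available for all $n$ and $k$.

\begin{thm}\label{thm:all}
Every $k$-convex domain $\Om\subset\R^{n+1}$ satisfies
\[\W_k(\Om)\leq\W_{k+1}(\Om)^{\frac{m+1}{m}}+\frac{1}{\Sn}\int_M\Big(u-\frac{m+1}{m}r_\Om\Big)_+H_k .\]
In particular, \eqref{AF} holds for every $k$-convex domain which is contained in a ball of radius $\frac{m+1}{m}r_\Om$.
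\end{thm}

\begin{rem}\label{rem:all}
The following two complements are proved in Section~\ref{sec:all}.
\begin{enumerate}[(i)]
\item Let $\Om$ be as in Proposition~\ref{prop:examples}(i), or strictly $k$-convex with circumradius less than $\frac{m+1}{m}r_\Om$. Then equality in \eqref{AF} holds only if $\Om$ is a ball.
\item Every domain with $0\leq u\leq\frac{n}{n-1}r_\Om$, mean convex or not, satisfies
\[\frac1{\Sn}\int_M(H_1)_+\geq\left(\frac{|M|}{\Sn}\right)^{\frac{n-1}{n}}.\]
This covers all $C^1$-small perturbations of a ball. For those, Glaudo \cite{Gla} proved the inequality under axial symmetry, and in general with an arbitrarily small loss in the constant.
\end{enumerate}
\end{rem}

\subsection{Eigenvalues of Hessian operators}

Let $\si_j$ be the $j$-th elementary symmetric polynomial. By a theorem of Wang \cite{Wang}, on a connected, strictly $k$-convex domain the problem
\[\si_{k+1}(\bn^2v)=\la|v|^{k+1}\quad\text{in }\Om,\qquad v=0\quad\text{on }\del\Om,\]
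has a non-zero solution with $\bn^2v\in\bar\Ga_{k+1}$ for exactly one $\la$. The solution is unique up to a factor, and the eigenvalue is
\[\la_{k+1}(\Om)=\inf\frac{\int_\Om(-v)\si_{k+1}(\bn^2v)}{\int_\Om|v|^{k+2}},\]
where $v\neq0$ ranges over the smooth functions on $\bar\Om$ with $\bn^2v\in\bar\Ga_{k+1}$ and zero boundary values.

The symmetrisation theory of Tso \cite{Tso} and Trudinger \cite{Tru97} for these operators rests on \eqref{AF} for the sublevel sets of $v$. Even in a convex domain these sets need not be starshaped, so that \cite{GL} does not apply to them. They are, however, covered by Proposition~\ref{prop:examples}(ii). We obtain the following Faber-Krahn inequality.

\begin{thm}\label{thm:FK}
Let $\Om\subset\R^{n+1}$ be starshaped and strictly $k$-convex, and let $B_R$ be the ball with $\W_k(B_R)=\W_k(\Om)$. Then
\[\la_{k+1}(\Om)\geq\la_{k+1}(B_R).\]
\end{thm}

\section{Definitions and Notation}\label{sec:notation}

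We consider domains $D\subset\R^{N+1}$, where $N=n$ or $N=n+1$. The outward normal of $\Si=\del D$ is $\nu$, the Weingarten operator is $A=d\nu$, and its eigenvalues are $\ka=(\ka_1,\dots,\ka_N)$. Euclidean derivatives are denoted by $\bn$. We call $D$ \emph{starshaped} if $\ip{X}{\nu}>0$ on $\Si$, where $X$ is the position vector. We write $X=(x,z)\in\R^N\times\R$, denote by $e$ the unit vector in the $z$-direction, and put $\nu_e=\ip{\nu}{e}$. In statements which only concern $\R^{n+1}$, the position vector is called $x$.

The G\r{a}rding cone is $\Ga_k=\{\si_1>0,\dots,\si_k>0\}$, and a symmetric matrix belongs to it if its vector of eigenvalues does. The domain $D$ is $k$-convex if $\ka\in\bar\Ga_k$ and \emph{strictly} $k$-convex if $\ka\in\Ga_k$. We use the following standard facts, see \cite{CNS3,TW}.
\begin{enumerate}[(i)]
\item $\Ga_k$ is an open convex cone which is invariant under adding non-negative matrices, and $\si_k$ and $\si_k/\si_{k-1}$ are increasing on it. Hence the function $\si_k^+$, which equals $\si_k$ on $\Ga_k$ and zero elsewhere, is continuous and non-decreasing.
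\item The restriction of a form in $\Ga_{k+1}$ to a hyperplane $\xi^\perp$ lies in $\Ga_k$. Conversely, if the restriction of a form lies in $\Ga_k$, then adding a large multiple of $\xi\otimes\xi$ gives a form in $\Ga_{k+1}$.
\item Newton's inequality $H_{j+1}H_{j-1}\leq H_j^2$ holds on all of $\R^N$, where $H_j=\si_j/\binom Nj$.
\end{enumerate}
A continuous function is called \emph{admissible} if the Hessians of its mollifications lie in $\bar\Ga_{k+1}$. This property is local, and it is preserved by finite maxima and locally uniform limits \cite{TW}.

The Newton tensors of $\Si$ are $T_{-1}=0$ and $T_j=\si_j\id-T_{j-1}A$. They are divergence free and satisfy
\[\tr T_j=(N-j)\si_j,\qquad\tr(T_{j-1}A)=j\si_j,\qquad T_{j-1}\geq0\quad\text{if }\ka\in\bar\Ga_j .\]
When ambient vectors are inserted into $T_j$, we mean their tangential parts. For $M=\del\Om\subset\R^{n+1}$, these properties give the Hsiung formula
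\begin{equation}\label{Hsiung}
\int_MH_{j-1}=\int_MuH_j .
\end{equation}
We abbreviate
\[S_j(D)=\int_\Si\si_j\quad(j\geq0),\qquad S_{-1}(D)=|D|,\qquad S_{-2}(D)=0.\]

Suppose that $\Si$ moves with outward normal speed $f$, and let $\chi=\chi(z)$ be smooth. The time derivative of $\si_j$ times the area element is $(j+1)f\si_{j+1}-T_{j-1}^{ab}\nabla^2_{ab}f$ times the area element, and $\nabla^2z=-\nu_eA$. Two integrations by parts give
\begin{equation}\label{evol}
\frac{d}{dt}\int_\Si\chi\si_j=\int_\Si f\Big((j+1)\chi\si_{j+1}+(j+1)\chi'\nu_e\si_j-\chi''T_{j-1}(e,e)\Big).
\end{equation}
Moreover $\frac{d}{dt}\int_D\chi=\int_\Si f\chi$. Taking $\chi=1$, we see that a family $(D_t)_{t\leq T}$ of $k$-convex domains satisfies
\begin{equation}\label{swept}
\int^T\!\!\int_{\del D_t}f\si_j\,dt\leq S_{j-1}(D_T),\qquad0\leq j\leq k.
\end{equation}

We quote two existence theorems, which will be applied in $\R^{n+2}$.

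\begin{thm}[Caffarelli/Nirenberg/Spruck \cite{CNS4}]\label{thm:CNS}
Let $\psi$ be smooth and positive on $\{r_1\leq|X|\leq r_2\}\subset\R^{N+1}$. Suppose that $|X|^k\psi$ is non-increasing along rays from the origin, at least $\binom Nk$ for $|X|=r_1$, and at most $\binom Nk$ for $|X|=r_2$. Then there is a starshaped, strictly $k$-convex domain whose boundary lies in this annulus and satisfies $\si_k(\ka)=\psi(X)$.
\end{thm}

\begin{thm}[Gerhardt \cite{Ger}, Urbas \cite{Urb}]\label{thm:GU}
The flow with outward speed $\si_{k-1}/\si_k$, starting from a starshaped, strictly $k$-convex domain, exists smoothly for all time and preserves both properties.
\end{thm}

\section{Proof of the inequality for the hull}\label{sec:key}

In this section we prove Theorem~\ref{thm:key}.

\subsection{A comparison principle}

\begin{lemma}\label{lem:Oka}
Let $D\subset\R^{N+1}$ be $k$-convex. Then $U_D=\dist(\cdot,\del D)^{-n-1}$ is admissible in $D$.
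\end{lemma}

\begin{proof}
The function $U_D$ is locally semiconvex, so the singular part of its Hessian is non-negative. Hence it suffices to check the Hessian off the cut locus, which is a closed null set. At distance $d$ from the boundary, its eigenvalues are a positive multiple of $(n+2,y(1))$, where
\[y_i(s)=\frac{d\ka_i}{1-sd\ka_i},\qquad0\leq s\leq1.\]
By continuity we may assume $\ka\in\Ga_k$. Since $\dot y_i=y_i^2$, the curve $y$ stays in $\Ga_k$, and along it $\dot H_j=NH_1H_j-(N-j)H_{j+1}$. By Newton's inequality, $q=H_{k+1}/H_k$ satisfies
\[\dot q=(N-k)q^2-(N-k-1)\frac{H_{k+2}}{H_k}\geq q^2 .\]
As $q$ is finite on $[0,1]$, this forces $q(1)\geq-1$. Therefore $\si_{k+1}+(n+2)\si_k\geq0$ at $y(1)$, which means $(n+2,y(1))\in\bar\Ga_{k+1}$.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $D\subset\R^{N+1}$ be $k$-convex, and let $V$ be admissible in $D$ and equal to $U_D$ plus a constant outside a compact subset of $D$. Let $\chi=\chi(z)\geq0$ be smooth. Suppose that near $\Si'=\{V=c\}\cap\supp\chi$ the function $V$ is smooth and has no critical points. Then
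\[\int_{\Si'}\chi\si_{k-1}\leq\int_{\del D}\chi\si_{k-1}+C_n\Big(\|\chi'\|_\infty S_{k-2}(D)+\|\chi''\|_\infty S_{k-3}(D)\Big).\]
\end{lemma}

\begin{proof}
For large $c_0$ the set $\{V=c_0\}$ is a parallel hypersurface, which converges smoothly to $\del D$ as $c_0\to\infty$. So we may prove the estimate with $\{V<c_0\}$ in place of $D$. On a neighbourhood of the closure of this set we mollify $V$ and add $\ep|X|^2$ and a small generic linear function. The result is a Morse function with Hessian in $\Ga_{k+1}$. It is uniformly close to $V$, and smoothly close near $\Si'$ and near $\{V=c_0\}$. Hence we may assume that $V$ itself is such a function.

The level sets of $V$ are then $k$-convex and move outward with speed $f=1/|\bn V|$. At distance $r$ from a critical point their curvatures are $O(1/r)$, and their area in the ball of radius $r$ about that point is $O(r^N)$. Thus for $j\leq k-1$ the integrals of $\si_j$ and $\chi\si_j$ are continuous across the critical values, and \eqref{swept} remains valid. Now integrate \eqref{evol} with $j=k-1$ from $c$ to $c_0$. The first term on the right is non-negative, and the other two are bounded by means of \eqref{swept}.
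\end{proof}

\subsection{Slender sequences}

From now on $N=n+1$. In this subsection we also allow $k=0$, in which case $k$-convexity is no condition. A sequence of domains $D_L\subset\R^{n+2}$, indexed by numbers $L\to\infty$, is called \emph{$k$-slender} if all $D_L$ are starshaped and strictly $k$-convex, and if for some $R$
\begin{equation}\label{slender}
D_L\subset\{|x|\leq R,\ |z|\leq RL\},\qquad S_k(D_L)\leq RL .
\end{equation}
We write $\Si_L=\del D_L$ and $\ze=z/L$. A \emph{test function} is a non-negative $\chi\in C_c^\infty((0,\infty))$, always evaluated at $\ze$. Primes still denote $z$-derivatives, so that $\chi'=O(L^{-1})$ and $\chi''=O(L^{-2})$. The next lemma says that slender sequences are cylindrical in an integral sense.

\begin{lemma}\label{lem:cyl}
Let $(D_L)$ be $k$-slender and $\chi$ a test function. There is $C=C(n,R,\chi)$ such that $S_j(D_L)\leq CL$ for all $j\leq k$, and
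\begin{align}
\int_{\Si_L}\chi\si_j|\nu_e|+\Big|\int_{\Si_L}\chi\big(\si_j-T_j(e,e)\big)\Big|&\leq C,\qquad0\leq j\leq k,\label{cyl1}\\
\Big|j\int_{\Si_L}\chi\si_j\ip x\nu-(n+1-j)\int_{\Si_L}\chi\si_{j-1}\Big|&\leq C,\qquad1\leq j\leq k.\label{cyl2}
\end{align}
In particular, $(D_L)$ is $j$-slender for $0\leq j\leq k$.
\end{lemma}

\begin{proof}
For $j\geq1$ and any smooth $\chi(z)$, we integrate the divergences of $\chi T_{j-1}e$, $\chi\nu_eT_{j-1}e$ and $\chi T_{j-1}x$ over $\Si_L$:
\begin{align}
j\int\chi\si_j\nu_e&=\int\chi'T_{j-1}(e,e),\label{I1}\\
\int\chi T_j(e,e)&=\int\chi\si_j\big(1-(j+1)\nu_e^2\big)+\int\chi'\nu_eT_{j-1}(e,e),\label{I2}\\
j\int\chi\si_j\ip x\nu&=\int\chi\big((n+2-j)\si_{j-1}-T_{j-1}(e,e)\big)+\int\chi'T_{j-1}(e,x).\label{I3}
\end{align}
Equation \eqref{I2} also holds for $j=0$, and in this case \eqref{I1} is replaced by $\int_{\Si_L}\chi\nu_e=\int_{D_L}\chi'$.

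For $\chi=1$, \eqref{I2} gives $\int T_{j-1}(e,e)\leq S_{j-1}$, and then \eqref{I3} gives $(n+1-j)S_{j-1}\leq jRS_j$. Together with \eqref{slender}, this proves $S_j\leq CL$. If $\chi$ is a test function, all terms containing $\chi'$ are therefore bounded.

On $\supp\chi$, starshapedness gives $z\nu_e>-R$, and hence $|\nu_e|\leq\nu_e+C/L$. So \eqref{I1} bounds the first term in \eqref{cyl1}, and then \eqref{I2} bounds the second. Finally \eqref{cyl2} follows from \eqref{I3} and \eqref{cyl1}.
\end{proof}

Although $\Si_L$ has dimension $n+1$, we normalise as in dimension $n$ and put
\[h_j=\si_j\Big/\binom nj,\qquad0\leq j\leq n.\]
Newton's inequality in $n+1$ variables is too weak for our purpose. We need its $n$-dimensional form, with an error term that is controlled by \eqref{cyl1}.

\begin{lemma}\label{lem:Newton}
Let $k\geq1$. There are constants $\beta$ and $C$, depending on $n$ and $k$, such that on every strictly $k$-convex hypersurface of $\R^{n+2}$
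\[\frac{h_{k+1}h_{k-1}}{h_k}\leq h_k+\beta\big(\si_k-T_k(e,e)\big)+C\nu_e^2\si_k .\]
\end{lemma}

\begin{proof}
Single out one principal curvature $a$, let $\ka'\in\R^n$ consist of the others, and put $p_j=H_j(\ka')$, $p_{-1}=0$. Then
\[h_j=p_j+\al_jap_{j-1},\qquad\al_j=\frac{j}{n+1-j}.\]
Consider the quadratic polynomial
\[P(s)=p_k^2-p_{k+1}p_{k-1}+s\,(p_kp_{k-1}-p_{k+1}p_{k-2})+s^2(p_{k-1}^2-p_kp_{k-2}).\]
Its constant and leading coefficients are non-negative. If $k\geq2$, then $P(s)\geq0$ for all real $s$. Indeed, the binary form $\prod_i(\xi+\ka_i'\eta)$ splits into real linear factors, and by Rolle's theorem so does its derivative in the direction $\del_\eta+s\del_\xi$. The normalised coefficients of this derivative are proportional to $p_{j+1}+sp_j$, and Newton's inequality for them reads
\[P(s)=(p_k+sp_{k-1})^2-(p_{k+1}+sp_k)(p_{k-1}+sp_{k-2})\geq0 .\]

Let $c=\al_{k+1}+\al_{k-1}-\al_k$. Since $\al_j$ is increasing in $j$, we have $\al_kc\geq\al_{k+1}\al_{k-1}\geq\al_{k-1}^2$. Hence
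\begin{align*}
h_k(p_k+cap_{k-1})-h_{k+1}h_{k-1}
&=p_k^2-p_{k+1}p_{k-1}+\al_{k-1}a\,(p_kp_{k-1}-p_{k+1}p_{k-2})\\
&\quad+a^2\big(\al_kc\,p_{k-1}^2-\al_{k+1}\al_{k-1}p_kp_{k-2}\big)\\
&\geq P(\al_{k-1}a)\geq0,
\end{align*}
where for $k=1$ we use $\al_0=0$.

Now $p_k+cap_{k-1}-h_k$ is a fixed multiple of $a\si_{k-1}(\ka')=\si_k-\si_k(\ka')$, and $\si_k(\ka')$ is the eigenvalue of $T_k$ belonging to $a$. Since $a$ was arbitrary, there is $\beta$ with
\[\Big(\frac{h_{k+1}h_{k-1}}{h_k}-h_k-\beta\si_k\Big)\id\leq-\beta T_k .\]
Evaluate this on the tangential part of $e$, which has squared length $1-\nu_e^2$, and add $\nu_e^2/(n+1)$ times its trace.
\end{proof}

For a $k$-slender sequence and a test function $\chi$ we define
\[I_0=\frac{1}{L|B|}\int_{D_L}\chi,\qquad I_{j+1}=\frac{1}{L\Sn}\int_{\Si_L}\chi h_j,\quad0\leq j\leq k .\]
By Lemma~\ref{lem:cyl} we may, and always will, pass to a subsequence along which $I_j\to\int\chi\,d\mu_j$ for all $\chi$, with finite measures $\mu_j$ on $(0,\infty)$. Let $w_j(\ze)$ be the density of the absolutely continuous part of $\mu_j$. It plays the role of $\W_j$ of the slice at height $L\ze$.

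\begin{prop}\label{prop:slice}
Let $0\leq k\leq n-1$. For every $k$-slender sequence,
\[w_{k+1}\geq w_k^{\frac{m}{m+1}}\qquad\text{almost everywhere.}\]
\end{prop}

\begin{proof}
We use induction on $k$. By starshapedness, the functions
\[\ze\mapsto\ze^{-n-1}\big|\{x\colon(x,L\ze)\in D_L\}\big|\]
are non-increasing. Since they converge weakly, they converge almost everywhere. The case $k=0$ thus follows from the co-area formula and the isoperimetric inequality in the slices.

Let $k\geq1$ and fix $T>0$. By Theorem~\ref{thm:GU} we can evolve each $D_L$ with speed
\[f=\frac{h_{k-1}}{h_k},\]
and we obtain domains $D_{L,t}$, $0\leq t\leq T$. At a point where $|x|$ or $|X|$ attains its maximum $r$, we have $\ka\geq(0,1/r,\dots,1/r)$ and hence $f\leq r$. So these maxima grow at most by the factor $e^T$. By \eqref{evol} and Newton's inequality, $\frac d{dt}S_k\leq CS_k$. Hence the sequences $(D_{L,t})_L$ satisfy \eqref{slender} with one constant for all $t\leq T$.

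Fix a test function $\chi$. We write $\simeq$, $\lesssim$, $\gtrsim$ for relations that hold up to a term whose norm in $L^1(0,T)$ is $O(1/L)$. From \eqref{evol}, \eqref{swept} and Lemma~\ref{lem:cyl} we get
\[\frac{d}{dt}I_j\simeq\frac{n+1-j}{L\Sn}\int\chi fh_j,\qquad0\leq j\leq k+1 .\]
For $j=k+1$ we apply Lemma~\ref{lem:Newton} and \eqref{cyl1}. For $j=k-1$ we use $h_{k-1}^2/h_k\geq2sh_{k-1}-s^2h_k$ with $s=\la e^t$, where $\la>0$ is arbitrary. This gives
\begin{align*}
\frac d{dt}I_{k+1}&\lesssim mI_{k+1},\qquad\frac d{dt}I_k\simeq(m+1)I_k,\\
\frac d{dt}I_{k-1}&\gtrsim(m+2)\big(2\la e^tI_k-\la^2e^{2t}I_{k+1}\big).
\end{align*}
We integrate the first two relations, insert the result into the third, and let $L\to\infty$. The limit measures $\mu_j^T$ of the sequence $(D_{L,T})$ then satisfy
\[\mu_k^T=e^{(m+1)T}\mu_k,\qquad\mu_{k-1}^T\geq\big(e^{(m+2)T}-1\big)\big(2\la\mu_k-\la^2\mu_{k+1}\big).\]
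The same relations hold for the densities. Since $(D_{L,T})$ is $(k-1)$-slender, the induction hypothesis gives $w_{k-1}^T\leq(w_k^T)^{(m+2)/(m+1)}$. Letting $T\to\infty$ through the integers, we find that almost everywhere
\[w_k^{\frac{m+2}{m+1}}\geq2\la w_k-\la^2w_{k+1}\]
for all rational, and hence for all real, $\la>0$. Where $w_k>0$, the choice $\la=w_k^{1/(m+1)}$ proves the claim.
\end{proof}

\subsection{Lifting a domain}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
We construct a $k$-slender sequence which contains a long cone over $\Om$ and has essentially no more $k$-th curvature than this cone.

\smallskip
\emph{(i) The equation.} Let $d$ be the signed distance from $M$, positive outside $\Om$, and let $\pi$ be the nearest point projection onto $M$. Fix $\ep>0$ and $g_0\in C^\infty(M)$ with
\[\si_k^+<g_0<\si_k^++\ep .\]
Let $\de>0$ be so small that $d$ and $\pi$ are smooth on $\{|d|\leq4\de\}$ and that $\si_k^+<g_0\circ\pi$ on the parallel hypersurfaces $\{d=s\}$, $0\leq s\leq2\de$. Choose a smooth non-increasing function $b$ with $b(s)=1$ for $s\leq2\de$ and $b(s)=0$ for $s\geq3\de$. Then choose $g\in C_c^\infty(\R^{n+1})$ such that
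\[g\geq\Lambda\ \text{ on }\bar\Om,\qquad g\geq g_0\circ\pi\ \text{ on }\{0\leq d\leq2\de\},\qquad g=b(d)\,g_0\circ\pi\ \text{ on }\{d\geq2\de\}.\]
The large constant $\Lambda=\Lambda(\Om)$ is specified in step (iii).

Let $\eta$ be smooth and non-increasing, with $\eta=1$ on $[0,5]$ and $\eta=0$ on $[6,\infty)$. On $\{z>0\}$ we use the coordinates $\ze=z/L$ and $y=x/\ze$. Define
\[\psi=\psi_1+\binom{n+1}{k}\frac{\eta(|X|)}{|X|^k}+\frac{L^{-3k}}{|X|^k},\qquad\psi_1=\ze^{-k}\eta(\ze)g(y),\]
with $\psi_1=0$ for $z\leq0$. This function is smooth and positive away from the origin. For large $L$ it satisfies the assumptions of Theorem~\ref{thm:CNS} with $r_1=1$ and $r_2=7L$. We obtain starshaped, strictly $k$-convex domains $D_L$, which contain the unit ball and satisfy
\[\si_k=\psi\quad\text{on }\Si_L .\]
Until the last step, $\ep$ and $\de$ are fixed and $L$ is large.

\smallskip
\emph{(ii) The sequence is $k$-slender.} The first two terms of $\psi$ are supported in a set $K=\{|x|\leq C,\ |z|\leq6L\}$. Let $\omega\perp e$ be a unit vector. At a point of $\Si_L$ which is farthest from $-L^2\omega$, we have $\si_k\geq(2L^2)^{-k}>L^{-3k}$, so this point lies in $K$. Hence on $D_L$
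\[\ip X\omega+L^2\leq|X+L^2\omega|\leq\max_K|X+L^2\omega|\leq L^2+C,\]
which is the first condition in \eqref{slender}.

The dilates of $\Si_L$ are mean convex and foliate $\R^{n+2}\setminus\{0\}$, so their unit normal field $Y$ has non-negative divergence. Integrating $\dive(\varphi Y)$ over the complement of $D_L$ gives
\begin{equation}\label{calib}
\int_{\Si_L}\varphi\leq\int_{\R^{n+2}\setminus D_L}|\bn\varphi|
\end{equation}
for every smooth $\varphi\geq0$ on $\{|X|\geq1\}$ with bounded support. A cut-off function gives $|\Si_L|\leq CL$. Moreover, $|\bn\psi_1|\leq C\ze^{-k-1}$ and $dX=L\ze^{n+1}dy\,d\ze$. Applying \eqref{calib} to the first two terms of $\psi$, we obtain $S_k(D_L)\leq CL$.

\smallskip
\emph{(iii) The domains contain a cone.} We claim that
\begin{equation}\label{cone}
\{d(y)<2\de,\ 0<\ze\leq3\}\subset D_L .
\end{equation}
Choose a smooth $\tau\colon[1,4]\to[0,2\de]$ which equals $2\de$ on $[2,3]$ and vanishes near $1$ and $4$. Let $Q$ be the set $\{d(y)<\tau(\ze),\ 1<\ze<4\}$, with its two edges rounded off from the inside at a scale depending only on $\Om$.

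On the two ends of $\del Q$, including the rounded edges, the curvatures are bounded in terms of $\Om$, while $\psi\geq4^{-k}\Lambda$. We choose $\Lambda$ such that $\si_k^+<\psi$ there. On the lateral part, the principal curvatures converge uniformly as $L\to\infty$ to $(0,\ka/\ze)$, where $\ka$ belongs to the hypersurface $\{d=\tau(\ze)\}$. Hence $\si_k^+<\psi$ on all of $\del Q$. Since $|X|^k\psi$ is non-increasing along rays, the same holds on $\del(sQ)$ for $0<s\leq1$.

For small $s$ we have $s\bar Q\subset D_L$. If $s\bar Q$ touched $\Si_L$ for a first $s\leq1$, then at the touching point
\[\psi=\si_k(\Si_L)\leq\si_k^+(\del(sQ))<\psi .\]
Thus $Q\subset D_L$, and \eqref{cone} follows from the starshapedness of $D_L$.

In particular, $w_0(\ze)\geq(\ze r_\Om)^{n+1}$ on $(0,3)$. Proposition~\ref{prop:slice}, applied with the orders $0,\dots,k$, now gives
\begin{equation}\label{chain}
w_{k+1}(\ze)^{\frac{m+1}{m}}\geq w_k(\ze)\geq(\ze r_\Om)^{m+1}\qquad\text{for a.e. }\ze\in(0,3).
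\end{equation}

\smallskip
\emph{(iv) The densities.} In the coordinates $(y,\ze)$, the characteristic functions of the complements of $D_L$ subconverge weakly-$*$ to a function $\vartheta$ with values in $[0,1]$. By \eqref{cone}, it vanishes where $d(y)<2\de$ and $\ze<3$.

Let $\chi$ be a test function supported in $(0,3)$. On its support $\si_k=\psi_1+O(L^{-3k})$. Hence \eqref{calib} with $\varphi=\chi\psi_1$ yields
\[\binom nk\Sn\int\chi\,d\mu_{k+1}\leq\iint\chi\,\ze^m\vartheta\,|\bn g|\,dy\,d\ze .\]
By the divergence theorem,
\[\int_{\Si_L}\chi\psi_1\ip x\nu=-\int_{\R^{n+2}\setminus D_L}\chi\dive_x(\psi_1x),\]
and so \eqref{cyl2} with $j=k$ yields
\[\binom nk\Sn\int\chi\,d\mu_k=-\iint\chi\,\ze^{m+1}\vartheta\dive(gy)\,dy\,d\ze .\]
Only the collar $\{2\de\leq d\leq3\de\}$ contributes to these integrals. There we have $\bn g=b'(d)\,(g_0\nu)\circ\pi+O(1)$, with a bound independent of $\de$. Define
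\[\theta_\ze(p)=\int_{2\de}^{3\de}\vartheta\big(p+s\nu(p),\ze\big)\,|b'(s)|\,ds\in[0,1],\qquad p\in M .\]
Then for almost every $\ze\in(0,3)$,
\begin{equation}\label{dens}
\begin{aligned}
\ze^{-m}w_{k+1}(\ze)&\leq\frac1{\Sn}\int_M\theta_\ze H_k^++C\ep+C_\ep\de,\\
\Big|\ze^{-m-1}w_k(\ze)&-\frac1{\Sn}\int_M\theta_\ze uH_k^+\Big|\leq C\ep+C_\ep\de,
\end{aligned}
\end{equation}
where $C$ depends only on $\Om$, and $C_\ep$ only on $\Om$ and $g_0$.

\smallskip
\emph{(v) An enclosing $k$-convex domain.} We claim that
\begin{equation}\label{enclose}
w_k(\ze)\geq\ze^{m+1}\W_k^*(\Om)\qquad\text{for a.e. }\ze\in(0,3).
\end{equation}
The slices of $D_L$ need not be $k$-convex, so we have to construct a competitor.

Let $\varrho_L(x,\ze)$ be the distance of $(x,L\ze)$ from the complement of $D_L$. By starshapedness, $\ze^{-1}\varrho_L(\ze y,\ze)$ is non-increasing in $\ze$, and it is $1$-Lipschitz in $y$. We apply Helly's selection theorem for a countable dense set of points $y$. Along a subsequence, for all but countably many $\ze_0\in(0,3)$ there is then a Lipschitz function $\varrho$ on $\R^{n+1}$ with
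\begin{equation}\label{Helly}
\sup_x|\varrho_L(x,\ze)-\varrho(x)|\to0\qquad\text{as }(L,\ze)\to(\infty,\ze_0).
\end{equation}
Fix such a $\ze_0$. The set $G=\{\varrho>0\}$ is open and bounded, and it contains $\ze_0\bar\Om$ by \eqref{cone}. Put $U=\varrho^{-n-1}$. The functions $U_{D_L}(x,L\ze_0+z)$ converge to $U(x)$ locally uniformly on $G\times\R$. By Lemma~\ref{lem:Oka}, $U$ is admissible on $G$.

Let $c>\max_{\ze_0\bar\Om}U+1$ and $G'=\{U<c+10\}\Subset G$. We mollify $U$ and add a small multiple of $|x|^2$ and a small constant. This gives a smooth function $v$ near $\bar G'$ with $\bn^2v\in\Ga_{k+1}$ and $|v-U|<\frac12$, for which $c$ is a regular value. Then
\[\Om'=\{x\in G'\colon v(x)<c\}\]
is a $k$-convex domain containing $\ze_0\Om$.

By \eqref{Helly} there is a compact interval $J'$ around $\ze_0$ such that, for large $L$, the set $Z=\{x\in\bar G',\ \ze\in J'\}$ lies in $D_L$ and $|U_{D_L}-U|<\frac12$ on $Z$. Let $\gamma(\ze)$ be a smooth function which vanishes on a smaller open interval $J\ni\ze_0$ and is at least $c+7$ at the ends of $J'$. On $Z$ we define
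\[V_1=c+3+\tfrac14\big(v(x)-c\big)-\gamma(\ze).\]
Since $\del_z^2V_1=O(L^{-2})$, this function is admissible for large $L$. We have $V_1<U_{D_L}$ on $\del Z$: for $x\in\del G'$ because $V_1<c+6$ and $U_{D_L}>c+9$, and at the ends of $J'$ because $V_1<0$. Hence
\[V=\max(U_{D_L},V_1)\ \text{ on }Z,\qquad V=U_{D_L}\ \text{ on }D_L\setminus Z\]
is admissible. For $\ze\in J$ we have $U_{D_L}<c+1$ over $\bar\Om'$, and by \eqref{Helly} we may assume that $U_{D_L}>c+9$ over the complement of $G'$. So for $\ze\in J$ the level set $\{V=c+3\}$ is the cylinder over $\del\Om'$, and $V=V_1$ near it.

We apply Lemma~\ref{lem:comp} with a test function supported in $J$. By Lemma~\ref{lem:cyl}, the error terms are bounded independently of $L$. Dividing by $L$ and passing to the limit, we obtain
\[\int\chi\,d\mu_k\geq\W_k(\Om')\int\chi\,d\ze\geq\ze_0^{m+1}\W_k^*(\Om)\int\chi\,d\ze .\]
Lebesgue's differentiation theorem gives \eqref{enclose}.

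\smallskip
\emph{(vi) Conclusion.} For each $\ep$ we choose $\de$ with $C_\ep\de\leq\ep$, and then one $\ze$ at which \eqref{chain}, \eqref{dens} and \eqref{enclose} hold. As $\ep\to0$, the functions $\theta_\ze$ subconverge weakly-$*$ in $L^\infty(M)$, and the limit $\theta$ has the required properties.
\end{proof}

\section{Proofs of the geometric inequalities}

\subsection{Outward minimising domains}

\begin{proof}[Proof of Theorem~\ref{thm:OM}]
The first statement follows from Theorem~\ref{thm:key}, since $\theta\leq1$. If $\Om$ is outward $k$-minimising, then $H_k^+=H_k$ and $\W_k^*(\Om)=\W_k(\Om)$, and we obtain \eqref{AF}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:examples}]
Let $\Om'\supset\Om$ be $k$-convex and let $B'$ be a large ball containing all domains in question. It suffices to find a bounded admissible function $V_0$ on $B'$ and a number $c$ such that $\{V_0<c\}=\Om$ and $V_0$ is smooth without critical points near $\del\Om$. Indeed, for $c'<c$ close to $c$ and for large $C$, the function
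\[V=\max(V_0,U_{\Om'}-C)\]
has the level set $\{V=c'\}=\{V_0=c'\}$ and agrees with $V_0$ near it. Lemmas~\ref{lem:Oka} and~\ref{lem:comp} with $\chi=1$ give $\W_k(\{V_0<c'\})\leq\W_k(\Om')$, and we let $c'\to c$.

(i) For small $\ep>0$, the level sets of $v$ are still regular and strictly $k$-convex on $\{v\geq-3\ep\}$. For large $p$, the function $e^{pv}$ is therefore admissible on $B'\cap\{v>-3\ep\}$. We take $V_0=\max(e^{pv},e^{-2p\ep})$ and $c=1$. If $\Om$ is starshaped, the dilates of its boundary provide the required level sets.

(ii) Let $V_1$ be the function just constructed for $\Om_0$, with $\ep$ so small that $V_1=e^{-2p\ep}$ near $\bar\Om$. For large $C$, the function $V_2=C(V_1-e^{-p\ep})$ is smaller than $v$ near $\bar\Om$, larger than $v$ near $\del\Om_0$, and larger than $t$ outside $\Om_0$. We take $V_0=\max(v,V_2)$ in $\Om_0$, $V_0=V_2$ outside $\Om_0$, and $c=t$.
\end{proof}

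\subsection{Arbitrary $k$-convex domains}\label{sec:all}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
For the moment let $\Om$ be any domain, and take $\theta$ from Theorem~\ref{thm:key}. Put
\[p=\frac{m+1}{m},\qquad w=\frac1{\Sn}\int_M\theta H_k^+,\qquad W=\frac1{\Sn}\int_MH_k^+ .\]
Theorem~\ref{thm:key} gives $r_\Om\leq w^{1/m}$, so the convexity of $s\mapsto s^p$ implies
\[w^p+pr_\Om(W-w)\leq W^p .\]
We split $uH_k^+$ into $\theta uH_k^+$ and $(1-\theta)uH_k^+$. For the first part we use Theorem~\ref{thm:key}, and for the second we use $u\leq pr_\Om+(u-pr_\Om)_+$. This gives
\begin{equation}\label{general}
\frac1{\Sn}\int_MuH_k^+\leq W^p+\frac1{\Sn}\int_M(u-pr_\Om)_+H_k^+ .
\end{equation}
If $\Om$ is $k$-convex, then $W=\W_{k+1}(\Om)$, and the left hand side equals $\W_k(\Om)$ by \eqref{Hsiung}. For the last statement we place the origin at the centre of the given ball.
\end{proof}

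\begin{proof}[Proof of Remark~\ref{rem:all}]
(i) Both hypotheses persist under small smooth deformations of $\Om$. In case of equality, the first variation of the deficit in \eqref{AF} therefore vanishes, i.e. $H_{k+1}=\la H_k$ for a constant $\la>0$. Newton's inequality gives $H_k\geq\la H_{k-1}$, whereas \eqref{Hsiung} gives
\[\int_MH_k=\int_MuH_{k+1}=\la\int_MuH_k=\la\int_MH_{k-1}.\]
So equality holds in Newton's inequality and $M$ is totally umbilic. Thus $\Om$ is a union of balls of radius $1/\la$, and equality in \eqref{AF} shows that there is only one.

(ii) Since $u\geq0$, we have $|M|=\int_MuH_1\leq\int_MuH_1^+$. Now use \eqref{general} with $k=1$.
\end{proof}

\subsection{The Faber-Krahn inequality for Hessian operators}

Once \eqref{AF} is known for sublevel sets, the argument is the symmetrisation from \cite{Tru97,Tso}.

\begin{proof}[Proof of Theorem~\ref{thm:FK}]
Let $v$ be a competitor in the definition of $\la_{k+1}(\Om)$. We add $\ep|x|^2$ and a small generic linear function, restrict to a regular sublevel set $\Om_1\Subset\Om$ at a level close to zero, and subtract this level. The Rayleigh quotient changes arbitrarily little. So we may assume that $v$ is a Morse function on $\bar\Om_1$ with $\bn^2v\in\Ga_{k+1}$ and zero boundary values.

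For $\min v<t\leq0$ put
\[\Om_t=\{v<t\},\qquad M_t=\del\Om_t,\qquad r(t)=\W_k(\Om_t)^{\frac1{m+1}}.\]
By Proposition~\ref{prop:examples}(ii), $\Om_t$ is outward $k$-minimising for every regular value $t$. Hence
\[r(t)\leq R,\qquad\W_{k+1}(\Om_t)\geq r(t)^m,\qquad|\Om_t|\leq|B|\,r(t)^{n+1}.\]
The first inequality holds because $\Om$ is a competitor for $\Om_t$, and the second is Theorem~\ref{thm:OM}. The third is Theorem~\ref{thm:key} with $k-1$ in place of $k$, or the isoperimetric inequality if $k=1$.

As in the proof of Lemma~\ref{lem:comp}, the function $r$ is continuous, and away from the finitely many critical values
\[r^mr'=\frac1{\Sn}\int_{M_t}\frac{H_k}{|\bn v|}>0 .\]
H\"older's inequality gives
\[\frac1{\Sn}\int_{M_t}H_k|\bn v|^{k+1}\geq\frac{\W_{k+1}(\Om_t)^{k+2}}{(r^mr')^{k+1}}\geq\frac{r^m}{(r')^{k+1}} .\]
Let $\phi$ be the inverse function of $r$, extended by zero to $[0,R]$. Integration by parts and the co-area formula yield
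\begin{align*}
\int_{\Om_1}(-v)\si_{k+1}(\bn^2v)&=\frac{1}{k+1}\binom nk\int_{\min v}^0\int_{M_t}H_k|\bn v|^{k+1}\,dt\\
&\geq\frac{\Sn}{k+1}\binom nk\int_0^R(\phi')^{k+2}r^m\,dr .
\end{align*}
The bound on $|\Om_t|$ gives $\int_{\Om_1}|v|^{k+2}\leq\Sn\int_0^R|\phi|^{k+2}r^n\,dr$. So the Rayleigh quotient of $v$ is at least
\[\frac{1}{k+1}\binom nk\frac{\int_0^R|\phi'|^{k+2}r^m\,dr}{\int_0^R|\phi|^{k+2}r^n\,dr}.\]
By uniqueness, the eigenfunction of $B_R$ is radial. Its profile is a negative solution of the Euler-Lagrange equation of this one-dimensional quotient, with eigenvalue $\la_{k+1}(B_R)$. By Picone's inequality it minimises the quotient among functions vanishing at $R$, and the proof is complete.
\end{proof}

\end{document}
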